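# Complete quaternionic Kähler manifolds of arbitrary homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 2, every connected countable CW complex of dimension at most n is homotopy equivalent to a complete Riemannian 4n-manifold with holonomy Sp(n)Sp(1), negative scalar curvature and bounded curvature. In particular, every countable group is the fundamental group of such a manifold, already in dimension eight. We construct such metrics on the cotangent bundle of every Stein manifold, and on twisted cotangent bundles of every projective manifold, of complex dimension at least two.

## 1. Introduction

Throughout, n ≥ 2, and manifolds are connected and second countable. A Riemannian 4n-manifold is *quaternionic Kähler* if its holonomy lies in Sp(n)Sp(1). It is then Einstein. For positive scalar curvature, the LeBrun–Salamon conjecture says that the complete examples are symmetric, and proofs have recently been announced [OA, HLW].

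We solve the topological realisation problem for the other sign: **which homotopy types, and which fundamental groups, occur for complete quaternionic Kähler manifolds of negative scalar curvature?**

### Previous results

Besides locally symmetric spaces, the main known complete examples in dimension at least eight are:

- Alekseevskii's homogeneous spaces [Al], and the infinite-dimensional families on $\mathbb R^{4n}$ of LeBrun [Le] (see also Biquard [Bi]).
- Explicit metrics from quaternionic quotients [Ga], and from the c-map and its relatives [CHM, CDS, Dy]. These include the aspherical quotients of Cortés, Röser and Thung [CRT], whose fundamental groups are built from arithmetic and Heisenberg lattices.
- Metrics on $\mathbb R\times P$, where $P$ is a $T^3$-bundle over a complete hyperkähler manifold, studied by Fowdar [Fo] and Cortés [Co]. These need not be aspherical, but their topology is tied to that of the hyperkähler base.

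For the four-dimensional analogue, self-dual Einstein metrics, Calderbank and Singer [CS] obtained arbitrary second Betti number and infinite topological type. Li and Liu [LL] constructed Poincaré–Einstein metrics, including anti-self-dual ones, on line bundles over surfaces.

There is also a local theory. Feix [Fe] and Kaledin [Ka] constructed a hyperkähler metric near the zero section of $T^*X$ for every real-analytic Kähler manifold $X$. Borówka and Calderbank [BC] and Borówka [Bo] obtained the quaternionic Kähler analogue, again only near the zero section.

### New results

Call a metric on a 4n-manifold **admissible** if it is complete, has holonomy *equal* to Sp(n)Sp(1), has scalar curvature $-4n(n+2)$, and its curvature tensor and each of its covariant derivatives are bounded.

**Theorem A.** *Every connected countable CW complex of dimension at most n is homotopy equivalent to a 4n-manifold with an admissible metric. Consequently:*

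1. *The homotopy types of complete quaternionic Kähler manifolds of negative scalar curvature are exactly those of connected, countable, finite-dimensional CW complexes.*
2. *For each fixed n ≥ 2, a group is the fundamental group of a complete manifold with holonomy Sp(n)Sp(1) if and only if it is countable.*

**Theorem B.** *The total spaces of the following bundles carry admissible metrics for which the zero section is totally geodesic.*

1. *$T^*X\otimes L^{-1}$, for any Stein manifold $X$ of complex dimension n and any complex line bundle $L$.*
2. *$T^*X\otimes L^{-k}$, for any projective manifold $X$ of complex dimension n, any ample $L$, and all large $k$. Given a real-analytic Kähler form $\omega\in2\pi c_1(L)$, the induced Kähler form on $X$ can be taken to be $k\omega$ for all large $k$.*
3. *$TN\oplus TN\oplus TN$, for any closed real-analytic Riemannian n-manifold $(N,g_N)$. The induced metric on $N$ can be any sufficiently large multiple of $g_N$.*

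To my knowledge these results are new, and Theorem A(2) was not known even for finitely presented groups. Our metrics have infinite volume. They do not address the open question of finite-volume examples that are not locally symmetric.

### Method

Our construction resembles Ionaş's description of toric quaternionic Kähler metrics [Io]. He lifts the symmetry to the Swann bundle and uses the equivariant moment map to fix the $\mathbb H^\times$-gauge. The metric then reads
$$s\,g=\frac{1}{2V}\,(\text{Gibbons–Hawking metric of the slice})-\Big|\frac{dV}{2V}+(\text{Sp(1) connection})\Big|^2,$$
where $V$ is the hyperkähler potential on the slice and $s$ is a multiple of the scalar curvature. For $s<0$, the term $(dV/V)^2$ can place the hypersurface $V=0$ at infinite distance. So a complete metric can come from data defined only on a small region bounded by $V=0$.

We work with a single circle in place of the torus. The slice is then a circle bundle over a hyperkähler manifold, and the analogous formula is Haydys's HK/QK correspondence [Ha], in the explicit form of [ACDM, MS]. We apply it to the generally incomplete Feix–Kaledin metric.

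The work is to make the whole hypersurface $V=0$ fit inside the domain of that metric, uniformly over a possibly noncompact base. Section 2 gives a quantitative Feix–Kaledin theorem, and Section 3 constructs the complete metrics. Section 4 produces suitable Kähler metrics on the base, and Section 5 deduces Theorem A.

### The existence theorem

Write $\Delta_r^m\subset\mathbb C^m$ for the open polydisc of radius $r$. Put $d^c=\frac i4(\bar\partial-\partial)$, so that $dd^c|z|^2$ is the Euclidean Kähler form. Write $\omega=\frac i2\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$.

**Definition.** An *r-chart* at a point $x$ of a Kähler manifold is a holomorphic chart centred at $x$, with image $\Delta_r^n$, in which $g_{j\bar k}(z)=G_{jk}(z,\bar z)$ for a holomorphic matrix function $G$ on $\Delta_r^{2n}$ satisfying
$$G(0,0)=I,\qquad \|G-I\|\le\tfrac12 .$$

The norm is the operator norm. This is a real-analytic version of bounded geometry in the sense of Cheng and Yau.

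A submanifold $X$ of a quaternionic Kähler manifold with quaternionic structure $Q$ is *totally complex* if $Q|_X$ has a parallel section $I_1$ with $I_1^2=-1$ and $I_1TX=TX$, such that $JTX\perp TX$ for all $J\in Q$ orthogonal to $I_1$.

**Theorem C.** *There is a constant $R(n)$ with the following property. Let $(X,\omega)$ be a complete Kähler manifold of complex dimension n with an $R(n)$-chart at every point. Let $L$ be a complex line bundle with $2\pi c_1(L)=[\omega]$ in $H^2(X,\mathbb R)$. Then the total space of $T^*X\otimes L^{-1}$ has an admissible metric for which the zero section is an isometric, totally geodesic, totally complex embedding of $X$.*

In Sections 2 and 3 we assume that $X$ has an $r$-chart at every point. "Large $r$" and all implicit constants depend only on $n$ and, where relevant, on the number of derivatives.

## 2. A quantitative Feix–Kaledin theorem

Let $\pi:T^*X\to X$ be the holomorphic cotangent bundle, with fibre coordinates $p_j$ and symplectic form $\Omega=\sum dp_j\wedge dz^j$. For a hyperkähler structure $(g,I_1,I_2,I_3)$, write $\omega_a=g(I_a\cdot,\cdot)$.

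**Theorem (Feix [Fe], Kaledin [Ka]).** *If $X$ is real-analytic Kähler, a neighbourhood of the zero section of $T^*X$ has a hyperkähler structure with $I_1$ the standard complex structure and $\omega_2+i\omega_3=\Omega$. The metric is invariant under $p\mapsto e^{it}p$ and restricts to the given metric on $X$.*

Near a point of the zero section, write $\omega_1=dd^cu$ with $u$ circle-invariant. The function $u$ is real-analytic, since the metric is Ricci-flat Kähler. Hence $u=\sum_{m\ge0}u_m$, where $u_m$ is a polynomial of bidegree $(m,m)$ in $(p,\bar p)$, and $dd^cu_0=\omega$.

A circle-invariant pluriharmonic function is independent of $p$. So the $u_m$ with $m\geq1$ are globally defined functions on $T^*X$.

In an $r$-chart, treat $w=\bar z$ and $q=\bar p$ as independent variables. As a potential for $\omega$ we use Calabi's diastasis
$$K(z,w)=\sum_{j,k}z^jw^k\int_0^1\!\!\int_0^1G_{jk}(sz,s'w)\,ds\,ds'.$$

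**Proposition 1.** *For large $r$, the series $v=\sum_{m\ge1}u_m$ converges on $\{|p|<3\}\subset T^*X$, and $\omega_1=\pi^*\omega+dd^cv$ and $\Omega$ define a hyperkähler structure there. In each $r$-chart, $u=K+v$ extends holomorphically to $\Delta_4^{4n}$, where*
$$u=z\cdot w+p\cdot q+O(1/r).\tag{1}$$
*Moreover, $u_1=|p|^2$, and for $|p|<3$,*
$$\sum_{m\ge2}m^2|u_m|=O(|p|^4/r^2).\tag{2}$$

*Proof.* At each point of a hyperkähler manifold there is a unitary coframe in which $\Omega$ is standard. So the complex Hessian of $u$ in the Darboux coordinates $(z,p)$ has the form $S^T\bar S$ with $S\in Sp(2n,\mathbb C)$. It is therefore itself symplectic. One block of this condition is
$$\sum_i\big(u_{z^iw^a}\,u_{p_iq_b}-u_{p_iw^a}\,u_{z^iq_b}\big)=\delta_{ab}.$$

The part of bidegree $(0,0)$ gives $u_1=\sum(G^{-1})_{bi}\,p_iq_b$, that is, $u_1=|p|^2$. For $m\ge2$, take the part of bidegree $(m-1,m-1)$, multiply by $(G^{-1})_{ac}\,p_cq_b$, and sum. Euler's identity gives
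$$m^2u_m=\sum_{a,b,c,i}(G^{-1})_{ac}\,p_cq_b\sum_{\substack{j+l=m\\ j,l\ge1}}\Big[(u_j)_{p_iw^a}(u_l)_{z^iq_b}-(u_j)_{z^iw^a}(u_l)_{p_iq_b}\Big].\tag{3}$$
By induction, each $u_m$ extends holomorphically to $\Delta_r^{2n}\times\mathbb C^{2n}$.

We estimate (3) using Nagumo norms. Put $\delta=r-\max_i(|z^i|,|w^i|)$ and
$$\|F\|_s=\sup\{\delta^s|F| : (z,w)\in\Delta_r^{2n},\ |p_i|,|q_i|\le1\}.$$
Cauchy's estimate on discs of radius $\delta/(s+1)$ gives
$$\|F_{z^i}\|_{s+1},\ \|F_{w^i}\|_{s+1}\le e(s+1)\|F\|_s.$$
If $F$ has degree at most $j$ in $p$ and in $q$, Bernstein's inequality gives $\|F_{p_i}\|_s,\|F_{q_i}\|_s\le j\|F\|_s$. Setting $b_j=j^2\|u_j\|_{2j-2}$, we obtain
$$\|(u_j)_{zw}\|_{2j}\le4e^2b_j,\qquad \|(u_j)_{pw}\|_{2j-1},\ \|(u_j)_{zq}\|_{2j-1}\le2e\,b_j,\qquad \|(u_j)_{pq}\|_{2j-2}\le b_j.$$

The entries of $G^{-1}$ are bounded by 2. Hence $b_1\le2n^2$, and (3) yields
$$b_m\le16e^2n^4\sum_{j+l=m}b_jb_l .$$
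Comparison with the Catalan recursion gives $b_m\le2n^2B^{m-1}$, where $B=128e^2n^6$. By homogeneity, with $\lambda=\max_i(|p_i|,|q_i|)$,
$$m^2|u_m|\le2n^2\lambda^2\,(B\lambda^2/\delta^2)^{m-1}.\tag{4}$$

For large $r$, the series $\sum_{m\ge2}u_m$ thus converges on $\Delta_4^{4n}$ and is $O(r^{-2})$. The Schwarz lemma gives $G=I+O(1/r)$ on $\Delta_4^{2n}$, and (1) follows. Applying (4) at the centre of each chart gives (2).

Every point with $|p|<3$ lies in the domain of (1) for a chart centred at its base point. So $v$ is real-analytic on $\{|p|<3\}$, and $\omega_1$ is positive there by (1) and Cauchy's estimates. Define $g$ from $\omega_1$ and $I_1$, and define $I_2,I_3$ from $g$ and $\Omega$. The quaternion relations and the equations $\nabla I_a=0$ are real-analytic identities that hold near the zero section. They therefore hold on the connected set $\{|p|<3\}$. ∎

## 3. Proof of Theorem C

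In this section $(a,b,c)$ denotes a cyclic permutation of $(1,2,3)$. We use a standard criterion.

**Lemma 2.** *Suppose that an almost quaternion-Hermitian manifold of dimension $4n\ge8$ is covered by local quaternionic frames $I_a$ whose Kähler forms satisfy*
$$\Theta_a=d\theta_a+\theta_b\wedge\theta_c$$
*for some 1-forms $\theta_a$. Then it is quaternionic Kähler with scalar curvature $-4n(n+2)$, and $\nabla I_a=\theta_c\otimes I_b-\theta_b\otimes I_c$.*

*Proof.* Differentiation gives $d\Theta_a=\theta_c\wedge\Theta_b-\theta_b\wedge\Theta_c$. So $\sum\Theta_a^2$ is closed and the $\Theta_a$ generate a differential ideal. By Swann's theorem [Sw], these two properties imply that the metric is quaternionic Kähler, including in dimension eight.

Write $\nabla I_a=\gamma_c\otimes I_b-\gamma_b\otimes I_c$ and put $\xi_a=\gamma_a-\theta_a$. Then $\xi_c\wedge\Theta_b=\xi_b\wedge\Theta_c$, so $\xi_b\wedge\xi_c\wedge\Theta_b=0$. In these dimensions, wedging with a nondegenerate 2-form is injective on 1-forms and on 2-forms. Thus, at each point, $\xi_a=t_a\xi$ for a single 1-form $\xi$, and $\xi\wedge(t_c\Theta_b-t_b\Theta_c)=0$. Every nonzero combination of the $\Theta_a$ is nondegenerate, so all $\xi_a$ vanish.

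Finally, on any quaternionic Kähler manifold,
$$d\gamma_a+\gamma_b\wedge\gamma_c=-\frac{\mathrm{scal}}{4n(n+2)}\,\Theta_a$$
(see [ACDM, §1.1]). This gives the scalar curvature. ∎

### Step 1. The manifold

Let $Z$ generate $p\mapsto e^{it}p$. Put $\alpha_0=g(Z,\cdot)$ and $\alpha_a=\iota_Z\omega_a$. Then
$$\mathcal L_Z\omega_2=-\omega_3,\qquad\mathcal L_Z\omega_3=\omega_2,\qquad\alpha_1=-d\mu,$$
where $\mu=d^cv(Z)=\frac12\sum m\,u_m$. Define
$$f=1-\mu,\qquad h=f+g(Z,Z),\qquad U=\{|p|<2,\ f>0\}.$$
The function $f$ plays the role of Ionaş's $V$.

By (2), $\mu=\frac12|p|^2+O(|p|^4/r^2)$. Also by (2), its radial derivative $\sum m^2u_m$ is positive for $0<|p|\le2$. So, for large $r$, each ray in a fibre meets $\{f=0\}\cap\{|p|\leq 2\}$ exactly once, transversally, at a point with $1<|p|<2$. It follows that:

- $0<f\le1$ on $U$;
- for each $\varepsilon>0$, the set $\{f\ge\varepsilon\}\subset U$ is proper over $X$;
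- a radial reparametrisation identifies $U$ circle-equivariantly with $T^*X$.

Let $S\to X$ be the unit circle bundle of $L^{-1}$, with generator $T$. Choose a connection form $\beta_0$ with $\beta_0(T)=1$ and $d\beta_0=\omega$. On $P=U\times_XS$, the vector field $Y=Z-T$ generates the free circle action $(p,s)\mapsto(e^{it}p,e^{-it}s)$. Set
$$M=P/\langle Y\rangle .$$
The radial reparametrisation followed by $(p,s)\mapsto p\otimes s$ identifies $M$ with the total space of $T^*X\otimes L^{-1}$.

### Step 2. The metric

On $P$ define
$$\sigma_1=\beta_0+d^cv,\qquad\sigma_2=\alpha_3,\qquad\sigma_3=-\alpha_2,\qquad\eta=\sigma_1-\alpha_0 .$$
Then $d\sigma_a=\omega_a$, and
$$\sigma_1(Y)=-f,\qquad \sigma_2(Y)=\sigma_3(Y)=0,\qquad\eta(T)=1,\qquad\eta(Y)=-h<0.$$
So $\mathcal H=\ker\eta$ projects isomorphically onto both $TU$ and $TM$. It is invariant under $Y$ and $T$.

The circle-invariant metric
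$$g'=\frac gf+\frac{\alpha_0^2+\alpha_1^2+\alpha_2^2+\alpha_3^2}{f^2}\tag{5}$$
on $U$ is Hermitian for each $I_a$. It equals $hg/f^2$ on $\mathbb HZ=\operatorname{span}(Z,I_1Z,I_2Z,I_3Z)$, and $g/f$ on the orthogonal complement. Transport $g'$ and $\operatorname{span}(I_1,I_2,I_3)$ to $M$ through $\mathcal H$. This gives an almost quaternion-Hermitian structure $(g_M,Q)$.

This is the HK/QK metric of [Ha, ACDM, MS]. We verify directly that it is quaternionic Kähler, since we need this at the zeros of $Z$ as well. Put $\theta_a=\sigma_a/f$. As $df=\alpha_1$,
$$\Theta_a:=d\theta_a+\theta_b\wedge\theta_c=\frac{\omega_a}{f}+\frac{\sigma_b\wedge\sigma_c-\alpha_1\wedge\sigma_a}{f^2}.$$
We have
$$(\theta_1,\theta_2,\theta_3)(Y)=(-1,0,0),\qquad \mathcal L_Y(\theta_1,\theta_2,\theta_3)=(0,-\theta_3,\theta_2).$$
Cartan's formula then gives $\iota_Y\Theta_a=0$ for each $a$. On $\mathcal H$ we have $\sigma_1=\alpha_0$, and hence
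$$\Theta_a|_{\mathcal H}=\frac{\omega_a}{f}+\frac{\alpha_0\wedge\alpha_a+\alpha_b\wedge\alpha_c}{f^2}=g'(I_a\cdot,\cdot).$$
So the pullbacks of the $\Theta_a$ by any local section of $P\to M$ are the Kähler forms of a local frame of $Q$. By Lemma 2, $g_M$ is quaternionic Kähler with scalar curvature $-4n(n+2)$.

The zero section is the fixed set of the isometric circle action induced by $T$, so it is totally geodesic. Along it, $f=1$ and all $\alpha_i$ vanish. Thus $g'=g$ there, and the embedding of $X$ is isometric.

Also $\theta_2=\theta_3=0$ along $X$, so $I_1$ is parallel along $X$. Since the zero section is complex Lagrangian for $\Omega$, it is totally complex.

### Step 3. Completeness

By (1), $g\ge\frac12\pi^*g_X$ on $U$ for large $r$. Both $f$ and $\pi$ descend to $M$. Since $f\le1$, equation (5) gives
$$g_M\ \ge\ \tfrac12\,\pi^*g_X+(d\log f)^2 .$$
As $X$ is complete, a bounded subset of $M$ lies in $\pi^{-1}(C)\cap\{f\ge\varepsilon\}$ for some compact $C\subset X$ and some $\varepsilon>0$. This set is compact by Step 1. Hence $M$ is complete.

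### Step 4. The holonomy

Over an $r$-chart, choose a section of $S$ that pulls $\beta_0$ back to $d^cK$. It identifies $M$ with $U$ over the chart. Under this identification $\eta=d^cu-\alpha_0$, and $\eta(Z)=1-h$. Projecting onto $\mathcal H$ along $Y$ gives
$$g_M=g'(\Psi\,\cdot,\Psi\,\cdot),\qquad\Psi=\mathrm{Id}+h^{-1}\eta\otimes Z,\qquad\Psi^{-1}=\mathrm{Id}-\eta\otimes Z.\tag{6}$$
Thus $g_M$ is a universal expression in the coordinates and the derivatives of $u$.

Let $g_\infty$ be the metric (6) for the flat potential $u=|z|^2+|p|^2$. Let $o$ be the point $z=0$, $p=(1,0,\dots,0)$, at which the flat model has $f=\frac12$. By (1), $g_M=g_\infty+O(1/r)$ near $o$, with all derivatives.

We claim that $\nabla\mathrm{Rm}\neq0$ at $o$ for $g_\infty$. The map
$$(z,p_1,p_2,\dots,p_n)\mapsto(-z,p_1,-p_2,\dots,-p_n)$$
preserves $g$, $Z$, $f$, $\eta$ and $\mathbb HZ$ up to the change of Darboux frame that it induces. To obtain an exact symmetry, we use instead
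$$(z,p)\mapsto(Dz,-\bar Dp),\qquad D=\operatorname{diag}(-1,i,\dots,i).$$
This map preserves $u$ and $Z$ and sends $\Omega$ to $-\Omega$, so it is an isometry of $g_\infty$. Its fixed set is the totally geodesic surface $z=0$, $p=(\rho e^{i\phi},0,\dots,0)$.

On this surface put $t=\rho^2/2$. Then $f=1-t$, $h=1+t$, $\Psi\partial_\rho=\partial_\rho$ and $\Psi\partial_\phi=\partial_\phi/h$. The induced metric is
$$\frac{1+t}{2t(1-t)^2}\,dt^2+\frac{2t}{(1+t)(1-t)^2}\,d\phi^2 .$$
Writing it as $ds^2+F^2d\phi^2$, we find $F_s=(1+t)^{-2}+2t/(1-t^2)$. Its Gauss curvature is therefore
$$-\frac{F_{ss}}F=-(1-t)^2\frac{dF_s}{dt}=-1+\Big(\frac{1-t}{1+t}\Big)^3 .$$
This has nonzero derivative at $t=\frac12$. Since the surface is totally geodesic, the claim follows.

For large $r$, therefore, $g_M$ is not locally symmetric. A quaternionic Kähler manifold of nonzero scalar curvature is locally irreducible [Be, Ch. 14]. By Berger's classification, its restricted holonomy is then Sp(n) or Sp(n)Sp(1). The first is excluded because $g_M$ is not Ricci-flat. The full holonomy preserves $Q$, so it equals Sp(n)Sp(1).

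### Step 5. Curvature bounds

It suffices to estimate at points of $U$ over the centre of an $r$-chart. Call a function *uniformly smooth* if, near the point in question, each coordinate derivative is bounded in terms of $n$ and its order. By (1), $h\geq\frac12$, and the components of $g^{\pm1}$, $I_a$, $f$, $h$ and $\Psi^{\pm1}$ are uniformly smooth.

If $|p|\le1$, then $f\ge\frac13$, and the bounds follow from (5) and (6).

If $|p|\ge1$, then $|Z|\ge\frac12$. Gram–Schmidt gives a uniformly smooth $g$-orthonormal frame $e_0,\dots,e_{4n-1}$ whose first four members span $\mathbb HZ$. Set
$$\epsilon_i=h^{-1/2}\Psi^{-1}e_i,\quad w_i=1\quad(i\le3),\qquad\qquad\epsilon_i=\Psi^{-1}e_i,\quad w_i=\tfrac12\quad(i\ge4).$$
Then $E_i=f^{w_i}\epsilon_i$ is a $g_M$-orthonormal frame. Also $[\epsilon_i,\epsilon_j]=\sum c_{ij}^k\epsilon_k$ with uniformly smooth coefficients.

Since $df=\alpha_1$ and $Zf=0$, we have $E_i\log f=\epsilon_if$ for $i\le3$, and $E_i\log f=0$ for $i\ge4$. So the $E_i$ preserve the ring of polynomials in $\sqrt f$ with uniformly smooth coefficients. Moreover,
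$$[E_i,E_j]=\sum_kf^{w_i+w_j-w_k}c_{ij}^kE_k+w_j(E_i\log f)E_j-w_i(E_j\log f)E_i .$$
Each exponent $w_i+w_j-w_k$ is a nonnegative multiple of $\frac12$, so all these coefficients lie in that ring.

By the Koszul formula, so do the components of every $\nabla^k\mathrm{Rm}$. As $0<f\le1$, we get $|\nabla^k\mathrm{Rm}|\le C(n,k)$.

Choosing $R(n)$ large enough for Proposition 1 and Steps 1–5 proves Theorem C. ∎

## 4. Proof of Theorem B

We use two elementary facts.

- A real-analytic Kähler metric has $r_0$-charts at all points of a given compact set, for some $r_0>0$.
- An $r_0$-chart for $\omega$ rescales to a $\sqrt k\,r_0$-chart for $k\omega$.

### Projective manifolds

The class $2\pi c_1(L)$ contains a real-analytic Kähler form, for example a multiple of a restricted Fubini–Study form. For any such form $\omega$, Theorem C applies to $(X,k\omega,L^k)$ once $k$ is large. This proves B(2).

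### A local criterion

The other two cases rest on the following lemma.

**Lemma 3.** *Given $n$ and $r$, there is $a_0$ with the following property. Let $a\ge a_0$. Suppose that, in a holomorphic chart centred at $x$ with image $\Delta^n_{a^{-3}}$, we have $\omega=dd^cK(z,\bar z)$, where $K$ is holomorphic on $\Delta^{2n}_{a^{-3}}$ and*
$$|K|\le2e^{5a/4},\qquad\big(K_{z^jw^k}(0,0)\big)\ge e^aI .$$
*Then there is an $r$-chart at $x$.*

*Proof.* Make a linear change $z=\Lambda\zeta$, $w=\bar\Lambda\xi$ so that the metric at the origin becomes $I$. Then $\|\Lambda\|\le e^{-a/2}$. In the new variables $K$ is defined on $\Delta_s^{2n}$, where $s=e^{a/2}a^{-3}/\sqrt n$.

On $\Delta_{s/2}^{2n}$, its third derivatives are bounded by
$$C_ne^{5a/4}s^{-3}=C_n'\,a^9e^{-a/4}.$$
For large $a$ we therefore have $s\ge2r$, and $\|G-I\|\le C''_n\,r\,a^9e^{-a/4}\le\frac12$ on $\Delta_r^{2n}$. ∎

### Stein manifolds

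We need entire functions that grow arbitrarily fast, but with controlled derivative.

**Lemma 4.** *Given integers $0=m_0<m_1<m_2<\cdots$, there is an entire function $A$ with nonnegative Taylor coefficients such that*
$$1\le A'\le A^2\ \text{ on }[0,\infty),\qquad A(j)\ge m_j\ \text{ for all }j\ge1 .$$

*Proof.* Put $x_k=1/j$ for $m_{j-1}<k\le m_j$. Let $y_0=1$, $y_k=x_k^k$ and $A(t)=\sum y_kt^k$. Since $x_k\to0$, the function $A$ is entire. Each term with $k\le m_j$ contributes at least 1 to $A(j)$. Also $A'\ge y_1=1$ on $[0,\infty)$.

The $x_k$ are nonincreasing and at most 1, so $y_{k+1}\le y_iy_{k-i}$ for $0\le i\le k$. Summing over $i$ gives $(k+1)y_{k+1}\le\sum_iy_iy_{k-i}$. Thus $A'\le A^2$ coefficient by coefficient. ∎

**Proposition 5.** *Let $X$ be Stein, $L$ a complex line bundle on $X$, and $r>0$. Then $2\pi c_1(L)$ contains a complete Kähler form with an $r$-chart at every point.*

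*Proof.* Since $X$ is Stein, $L$ has a holomorphic structure and is generated by finitely many sections. Pulling back a Fubini–Study form gives a real-analytic closed $(1,1)$-form $\omega_0\ge0$ in the class $2\pi c_1(L)$.

Choose a proper holomorphic embedding $\iota:X\to\mathbb C^d$. After adding a constant coordinate, we may assume that $\tau=|\iota|^2\ge1$.

Each set $\{\tau\le j+1\}$ is compact. So there is a constant $c_j\geq1$ such that every point $x$ of this set is the centre of a chart with image $\Delta^n_{1/c_j}$ in which:

- $d\iota$ is a Euclidean isometry at the origin;
- $\tau(z)\le\tau(x)+c_j\max_k|z^k|$;
- $\omega_0=dd^cK_0(z,\bar z)$, with $K_0$ holomorphic and $|K_0|\le c_j$ on $\Delta^{2n}_{1/c_j}$.

Take $A$ from Lemma 4 with $m_j\ge\max(c_j,a_0,5)$ for $j\geq 1$, and set
$$\omega=\omega_0+dd^c\,e^{A(\tau)} .$$
The function $e^A$ is convex on $[0,\infty)$ and $A'\ge1$, so
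$$\omega\ge e^{A(\tau)}dd^c\tau .\tag{7}$$
In particular $\omega$ dominates the induced Euclidean metric, so it is Kähler and complete.

Fix $x$ with $j\le\tau(x)<j+1$, and put $a=A(\tau(x))\ge m_j$. Restrict the chart at $x$ to $\Delta^n_{a^{-3}}$. There
$$\tau(z)\le\tau(x)+a^{-2}\le\tau(x)+\frac1{5a}.$$
Since $(1/A)'\ge-1$, we have $A\big(\tau(x)+\frac1{5a}\big)\le\frac{5a}4$.

The potential of $\omega$ has the holomorphic extension
$$K(z,w)=K_0(z,w)+\exp A\Big(\sum_{l}\iota_l(z)\,\overline{\iota_l(\bar w)}\Big).$$
By Cauchy–Schwarz and the nonnegativity of the coefficients of $A$,
$$|K|\le a+e^{5a/4}\le2e^{5a/4}.$$
By (7), the metric at the origin is at least $e^aI$. Lemma 3 now gives an $r$-chart at $x$. ∎

Proposition 5 with $r=R(n)$, together with Theorem C, proves B(1).

### Real-analytic Riemannian manifolds

Let $N^{\mathbb C}$ be a complexification of $N$. The complexified exponential map $v\mapsto\exp(iv)$ identifies a neighbourhood of the zero section of $TN$ real-analytically with a neighbourhood of $N$ in $N^{\mathbb C}$. Complex conjugation corresponds to $v\mapsto-v$.

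Put $\varrho=|v|^2$. In complexified coordinates $x+iy$,
$$\varrho=\sum(g_N)_{jk}(x)\,y^jy^k+O(|y|^3).$$
So, for small $\varepsilon$, the function $\varrho$ is strictly plurisubharmonic near the compact closure of $X=\{\varrho<\varepsilon\}$. On $X$ set $\psi=1/(\varepsilon-\varrho)$ and $\omega=dd^ce^\psi$. Then
$$\omega\ge e^\psi\psi^2\,dd^c\varrho+e^\psi\,d\psi\wedge d^c\psi .\tag{8}$$
The exhaustion $\psi$ therefore has bounded gradient, and $\omega$ is complete.

Conjugation is an isometry, so its fixed set $N$ is totally geodesic. Since $d\varrho=0$ along $N$, the induced metric on $N$ is a constant multiple of $g_N$.

By compactness, the points of $\overline X$ are centres of charts of $N^{\mathbb C}$ of a fixed size in which $dd^c\varrho$ is uniformly positive and the holomorphic extension $\varrho(z,w)$ has uniformly bounded first derivatives.

Suppose that $x\in X$ and that $a=\psi(x)$ is large. On $\Delta^{2n}_{a^{-3}}$ we then have $|\varrho(z,w)-\varrho(x)|\le1/(5a)$. So the restricted chart lies in $X$, and $|\psi(z,w)|\le5a/4$. By (8), the metric at the origin is at least $e^aI$.

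Lemma 3 thus gives 1-charts outside a compact subset of $X$. Hence there are $r_0$-charts everywhere, for some $r_0>0$. Theorem C applies to $k\omega$, with $L$ trivial, for all large real $k$.

Finally, $X$ is diffeomorphic to $TN$, and as a real vector bundle $T^*X$ is the pullback of $TN\oplus TN$. Its total space is therefore that of $TN\oplus TN\oplus TN$. This proves B(3). ∎

## 5. Proof of Theorem A

We use the following theorem of Eliashberg [El] for $n\ge3$ and Gompf [Go] for $n=2$; see also [FS, §§6–7].

> An open almost complex manifold of real dimension $2n$ that has an exhausting Morse function with all indices at most $n$ is homeomorphic to a Stein manifold.

Let $\mathcal K$ be a connected countable CW complex of dimension at most $n$. We recall the standard thickening that produces such a manifold homotopy equivalent to $\mathcal K$.

Collapse a maximal tree, and order the cells so that each is attached to the union of the earlier ones. This gives finite subcomplexes $\mathcal K_0\subset\mathcal K_1\subset\cdots$, with $\mathcal K_0$ a point. Starting from a ball, we build compact parallelised $2n$-manifolds $W_j$, with handles of index at most $n$, and compatible homotopy equivalences $\mathcal K_j\to W_j$.

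Suppose that the next cell has dimension $k\le n$. The pair $(W_j,\partial W_j)$ is $(n-1)$-connected, so the attaching map can be pushed into $\partial W_j$. By general position it can be made an embedding of $S^{k-1}$. Its normal bundle is stably trivial and has rank $2n-k\ge k$, so it is trivial.

The map $\pi_{k-1}O(2n-k)\to\pi_{k-1}O(2n)$ is onto. So we can choose the normal framing in such a way that the parallelisation extends over the attached $k$-handle. This defines $W_{j+1}$.

Insert a collar at each stage, and add an infinite collar if $\mathcal K$ is finite. The union is a parallelisable, hence almost complex, manifold homotopy equivalent to $\mathcal K$. It has an exhausting Morse function with indices at most $n$.

Thus $\mathcal K$ is homotopy equivalent to a Stein manifold $X$ of complex dimension $n$. By Theorem B(1), the total space $T^*X\simeq\mathcal K$ carries an admissible metric.

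Conversely, every smooth manifold has the homotopy type of a countable finite-dimensional CW complex, and so has countable fundamental group. Every countable group is the fundamental group of a countable 2-complex. Statements (1) and (2) follow. ∎

## 6. Two further consequences

**Corollary 6.** *A compact complex manifold of dimension $n\ge2$ is a totally complex submanifold of some complete quaternionic Kähler manifold of negative scalar curvature if and only if it is projective.*

*Proof.* Sufficiency follows from Theorem C, as in the proof of B(2). Necessity is well known. A totally complex submanifold is Kähler, and $\gamma_2=\gamma_3=0$ along it, in the notation of Lemma 2. So the curvature $d\gamma_1$ of the oriented plane bundle $I_1^\perp\subset Q$ is a nonzero constant multiple of the Kähler form. Kodaira's embedding theorem applies. ∎

A *quaternionic contact structure* [Bi] is a codimension-three distribution that is locally the kernel of three 1-forms whose differentials restrict to the Kähler forms of a quaternion-Hermitian structure on it.

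**Corollary 7.** *In Theorem B(2), the sphere bundle of $T^*X\otimes L^{-k}$ has a quaternionic contact structure. Hence, for each $n\ge2$, the fundamental group of any projective manifold is that of a closed quaternionic contact $(4n-1)$-manifold.*

*Proof.* The sphere bundle is $(\partial U\times_XS)/\langle Y\rangle$. On $\partial U$ we have $f=0$, so all three forms $\sigma_a$ annihilate $Y$. Their span is $Y$-invariant, so their common kernel descends to the quotient.

We still have $h>0$ on $\partial U$. Through $\mathcal H$, the descended distribution is identified with $(\mathbb HZ)^\perp$. On it, the forms $d\sigma_a=\omega_a$ are the Kähler forms of $(g,I_a)$. This remains true after pullback by a local section, because $\iota_Yd\sigma_a=\alpha_a$ vanishes on $(\mathbb HZ)^\perp$.

The fibre $S^{2n-1}$ is simply connected, so the sphere bundle has fundamental group $\pi_1(X)$. Finally, taking products with projective spaces and applying the Lefschetz hyperplane theorem realises the fundamental group of any projective manifold in each complex dimension $n\ge2$. ∎
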